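\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{claim}[definition]{Claim}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\re}{\operatorname{Re}}
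\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Slow entropy and spectrum of some systems\\ without smooth models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The smooth realization problem asks which measure-preserving transformations are isomorphic to volume-preserving diffeomorphisms of compact manifolds. We show that no bound on slow entropy at a given scale guarantees such a model, and that realization can fail already for the Koopman operator. For every sequence $a_n\to\infty$ we construct two ergodic transformations whose Hamming covering numbers are eventually at most $a_n$. The first is a two-point extension of a circle rotation, admits a good cyclic approximation, and is not a factor of any $C^{1+\beta}$ diffeomorphism with an absolutely continuous invariant probability measure. The second is weakly mixing and is spectrally disjoint from all ergodic diffeomorphisms of this kind.
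\end{abstract}

\section{Introduction}

The \emph{smooth realization problem} goes back to J.~von Neumann \cite{Ne}. It asks which abstract measure-preserving transformations occur in classical dynamics. In this paper a \emph{smooth system} $(M,f,\mu)$ consists of a compact manifold $M$ of any dimension, possibly with boundary, a $C^{1+\beta}$ diffeomorphism $f$ with $\beta>0$, and an invariant probability measure $\mu$ that is absolutely continuous with respect to volume. A.~Kushnirenko proved that smooth systems have finite entropy \cite{Ku}. If singular measures are allowed, then finite entropy is the only restriction on an ergodic transformation, by a theorem of D.~Lind and J.-P.~Thouvenot \cite{LT}.

A.~Katok and J.-P.~Thouvenot \cite{KT} introduced \emph{slow entropy} in order to find finer restrictions. It measures the growth of the number of Hamming balls needed to cover most orbit segments, and they used it to show that some $\Z^2$-actions grow too fast to have a smooth model. We refer to \cite{KKW} for a survey. For a single transformation the problem remained open until a recent preprint of OpenAI \cite{OAI}. It constructs an ergodic transformation of zero entropy that is not isomorphic to any $C^\infty$ diffeomorphism preserving a positive smooth density. That theorem gives no information on the slow entropy or the spectrum of the example. It also leaves open the formulation in \cite{FW}, where the measure is only equivalent to volume.

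One may still hope that every transformation of sufficiently slow orbit growth has a smooth model. The natural test cases are transformations with fast periodic approximation, for which the \emph{Approximation by Conjugation} (AbC) method of D.~Anosov and A.~Katok \cite{AK} was designed. S.~Banerjee, P.~Kunde and D.~Wei \cite{BKW} showed that abstract AbC transformations with good cyclic approximation attain every value of upper polynomial slow entropy, and they pointed out that their constructions need not be smooth. We show that this hope fails at every growth rate.

Let $S_\cP(T,n,\varepsilon)$ denote the Hamming covering number (see Section \ref{sec:slow}). We say that $T$ has \emph{complexity below $(a_n)$} if, for every finite partition $\cP$ and every $\varepsilon>0$, we have $S_\cP(T,n,\varepsilon)\le a_n$ for all large $n$.

\begin{theorem}[Slow systems without smooth models]\label{thm:A}
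For every sequence $a_n\to\infty$ there are an irrational $\alpha$ and a measurable function $c:\TT\to\{\pm1\}$ such that the transformation
\[
T(x,s)=(x+\alpha,\,c(x)s)\qquad\text{on }\TT\times\{\pm1\}
\]
admits a good cyclic approximation, has complexity below $(a_n)$, and is not a factor of any smooth system.
\end{theorem}

In particular, $T$ is ergodic, rigid and of rank one. Thus the existence of a smooth model can be lost by passing to a two-point extension, even over a circle rotation.

A weaker form of the realization problem asks only for a smooth system with the same Koopman operator. Our main result shows that this can be impossible too. In fact, it may happen that no part of the spectrum is realized.

\begin{theorem}[A spectral obstruction]\label{thm:B}
For every sequence $a_n\to\infty$ there is a weakly mixing transformation $T$ with complexity below $(a_n)$ that is spectrally disjoint from every ergodic smooth system. In particular, $T$ is not spectrally isomorphic to any smooth system.
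\end{theorem}

The example is a Gaussian--Kronecker automorphism. B.~Fayad and A.~Katok asked for a smooth realization of a system of this type \cite[Section 7]{FK}, and M.~Benhenda \cite{Be} gave one on an infinite-dimensional space. Theorem \ref{thm:B} shows that some of these systems have no model in finite dimension. By a result of S.~Ferenczi \cite{Fe}, an ergodic transformation with complexity below \emph{every} sequence tending to infinity has discrete spectrum. Hence $T$ must depend on $(a_n)$, and the growth statement is optimal.

It follows that no value of slow entropy implies the existence of a smooth model.

\begin{corollary}\label{cor:C}
Let $a_n(t)$ be a scale with $a_n(t')/a_n(t)\to\infty$ whenever $t<t'$. Every ergodic transformation has an ergodic extension with the same upper and lower slow entropy at this scale that is not spectrally isomorphic to any smooth system.
\end{corollary}

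Both theorems rest on an inequality that holds in every smooth system (Theorem \ref{thm:obstruction}). Roughly speaking, if an observable has correlations of size $m^{-1/2}$ at each of $m$ dyadic time scales, then these correlations come from a part of the observable that has very small entropy. The inequality can be applied on sets of tiny measure and in tiny frequency bands. We can therefore violate it at each stage of a construction on a part of the space, or of the spectrum, that is too small to affect the covering numbers.

The closest earlier argument is the switching estimate of \cite{OAI}. It joins the past of one orbit to the future of a nearby one, with control of the resulting measure, at an entropy cost per unit time whose sixteenth powers are summable over dyadic scales. Proposition \ref{prop:shadow} is an estimate of the same kind with a different proof. It bounds the sum of the \emph{first} powers of the mean costs over $m$ scales by $O(\log m)$. Our applications need a bound $o(\sqrt m)$. The heuristic reason is that two Gaussian variables with correlation $\rho$ have common information, in the sense of A.~Wyner \cite{Wy}, of order $\rho$, although their mutual information is of order $\rho^2$.

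The proof uses the H\"older continuity of $Df$ and says nothing about $C^1$ models. It also does not address systems with discrete spectrum.

\paragraph{Plan of the rest of the paper:} Section \ref{sec:prelim} collects definitions and two elementary lemmas. In Section \ref{sec:shadow} we prove the shadowing estimate, and in Section \ref{sec:obstruction} we deduce the inequality for smooth systems. Theorem \ref{thm:A} is proved in Section \ref{sec:cyclic}. Theorem \ref{thm:B} and Corollary \ref{cor:C} are proved in Section \ref{sec:spectral}.

\section{Definitions and Preliminaries}\label{sec:prelim}

All transformations are invertible and act on standard probability spaces. We write $\TT=\R/\Z$ and $e(\theta)=\exp(2\pi\ii\theta)$. The Euclidean norm of a vector is $|\cdot|$, and $H$ denotes Shannon entropy with natural logarithms.

\subsection{Measure-theoretic slow entropy}\label{sec:slow}

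Let $\cP$ be a finite partition. The $\cP$-name of length $n$ of a point $x$ lists the atoms containing $x,Tx,\dots,T^{n-1}x$. The $\varepsilon$-Hamming ball around $x$ consists of the points whose name differs from that of $x$ in fewer than $\varepsilon n$ places. Let $S_\cP(T,n,\varepsilon)$ be the least number of such balls that cover a set of measure greater than $1-\varepsilon$.

A \emph{scale} is a family of sequences $a_n(t)$, $t>0$, increasing to infinity in $n$ and increasing in $t$. The upper slow entropy of $T$ at this scale is
\[
\sup_{\cP}\ \lim_{\varepsilon\to0}\ \sup\Big\{t>0:\limsup_{n\to\infty}S_\cP(T,n,\varepsilon)/a_n(t)>0\Big\},
\]
where $\sup\emptyset=0$. The lower slow entropy is defined with $\liminf$. In both cases $\cP$ may be restricted to an increasing generating sequence of partitions \cite[Proposition 1]{KT}.

Fix a sequence $a_n\to\infty$. We call a measurable function $h$ \emph{slow} if for every $\varepsilon>0$ there is $C$ with the following property. For all large $n$ there are a partition with at most $(\log a_n)^C$ atoms and functions $h_0,\dots,h_{n-1}$, constant on its atoms, such that $\mu(|h\circ T^t-h_t|>\varepsilon)<\varepsilon$ for all $0\le t<n$.

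\begin{lemma}\label{lem:slow}
If a family of slow functions and their translates under $T$ generate the $\sigma$-algebra, then $T$ has complexity below $(a_n)$.
\end{lemma}
\begin{proof}
Translates of slow functions are slow, as are limits in measure. By taking joins of partitions, a continuous function of finitely many slow functions is slow. Hence every measurable function is slow.

Apply this to the function that numbers the atoms of $\cP$. For large $n$ we get a partition with at most $(\log a_n)^C\le a_n$ atoms and one word for each atom, such that the mean Hamming distance between the name of a point and the word of its atom is less than $\varepsilon^2/2$. Outside a set of measure less than $\varepsilon$ this distance is less than $\varepsilon/2$. The remaining points of each atom lie in a single $\varepsilon$-Hamming ball.
\end{proof}

\subsection{Periodic approximation and spectral notions}

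A transformation $T$ admits a \emph{good cyclic approximation} if there are partitions $\xi_i$ into $q_i$ sets of equal measure, converging to the partition into points, and cyclic permutations $T_i$ of $\xi_i$ such that $\sum_{c\in\xi_i}\mu(Tc\,\triangle\,T_ic)=o(1/q_i)$. Such a transformation is ergodic, rigid and of rank one \cite{KS,K}.

The Koopman operator is $Uh=h\circ T$. The spectral measure $\sigma_h$ on $\TT$ is defined by $\ip{U^th}{h}=\int e(t\theta)\,d\sigma_h$. Two systems are \emph{spectrally disjoint} if their maximal spectral types on the functions of mean zero are mutually singular.

Let $\sigma$ be a symmetric nonatomic probability measure on $\TT$. The \emph{Gaussian automorphism} of $\sigma$ is the shift of the real centered stationary Gaussian process with spectral measure $\sigma$. It is weakly mixing, and its maximal spectral type on the functions of mean zero is $\sum_{p\ge1}\sigma^{*p}/p!$, see \cite[Chapter 14]{CFS}.

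\subsection{Regular partitions of smooth systems}\label{sec:regular}

Let $(M,f,\mu)$ be a smooth system of dimension $d\ge1$, with $0<\beta\le1$. If $M$ has a boundary, we attach a collar, which carries no mass, and extend $f$ to a $C^{1+\beta}$ map on a neighborhood of $M$.

Cover $M$ by finitely many small open balls $B_i$. We choose their radii so that the $r$-neighborhood of $\partial B_i$ has $\mu$-measure $O(r)$. Almost every radius will do, because a monotone function is differentiable almost everywhere. We call the partition $\cQ$ (mod $0$) into the open sets $B_i\setminus\bigcup_{j<i}\overline{B_j}$ \emph{regular}. Regular partitions can have arbitrarily small diameter. Hence the functions that are constant on the atoms of some regular partition are dense in $L^2(\mu)$.

Using charts, we identify the atoms of $\cQ$ with disjoint open subsets of $[0,1]^d$. Let $X$ be their union and $\delta(x)=\operatorname{dist}(x,\R^d\setminus X)$. Then $f$ is a partially defined map of $X$, and $\mu\ll\Leb$. There is $\Lambda\ge3$ such that:
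\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} $\mu(\delta<r)\le\Lambda r$ for all $r>0$;
\item\label{R2} if $\delta(x),\delta(fx)\ge\Lambda r$, then $f$ is defined on the ball $B(x,r)$, and for $y$ in this ball $\|Df(y)\|\le\Lambda$ and $\|Df(y)-Df(x)\|\le\Lambda r^\beta$.
\end{enumerate}
For a word $u=u_0\dots u_{n-1}$ of atoms, $[u]$ is the set of $y\in X$ such that $f^ty$ is defined and lies in $u_t$ for all $t<n$.

\subsection{An entropy estimate}

The following standard estimate shows that a partition of small entropy sees little of a subgaussian vector.

\begin{lemma}\label{lem:entropy}
Let $\Gamma$ be a random vector in $\CC^k$ with $\E\exp(\re\ip{\Gamma}{v})\le K\exp(s^2|v|^2/2)$ for all $v\in\CC^k$. Then $\E|\E(\Gamma|\cZ)|^2\le2s^2(H(\cZ)+\log K)$ for every finite partition $\cZ$.
\end{lemma}
\begin{proof}
Let $v$ be the mean of $\Gamma$ on an atom of probability $p>0$. Jensen's inequality on this atom gives
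\[
p\exp(|v|^2/s^2)\le\E\exp(\re\ip{\Gamma}{v}/s^2)\le K\exp\big(|v|^2/(2s^2)\big).
\]
Thus $|v|^2\le2s^2\log(K/p)$, and we average over the atoms.
\end{proof}

\section{A shadowing method}\label{sec:shadow}

In this section we show that the joint distribution of the two halves of a name is dominated by a sum of few product measures. We fix a smooth system and a regular partition.

\begin{proposition}\label{prop:shadow}
For every $\varepsilon>0$ there are a set $\cE$ with $\mu(\cE)<\varepsilon$, a constant $C$, and measurable functions $D_N:M\to\{1,2,\dots\}$, for even $N$, with the following properties.
\begin{enumerate}[label=(\arabic*)]
\item (Few product measures) For $N=2n$ and every integer $t\ge1$, the measure
\[
(u,v)\mapsto\mu\big\{x\in[uv]:\ D_N(x)\le t,\ f^sx\notin\cE\text{ for some }0\le s<N\big\}
\]
on pairs of words of length $n$ is bounded above by a sum of at most $e^{Ct}$ product measures, of total mass at most $C$.
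\item (Small total cost) For all integers $\ell\ge1$ and $m\ge2$,
\[
\sum_{j=1}^m2^{-j}\int D_{2^j\ell}\,d\mu\le C\ell\log m .
\]
\end{enumerate}
\end{proposition}

Let $N\ge2$, and suppose that $x_t=f^tx$ lies in $X$ for $0\le t<N$. As in the theory of finite-time shadowing (see \cite{Pa}), we consider the linearized orbit equation
\[
L_N(x):(\R^d)^N\to(\R^d)^{N-1},\qquad (L_N(x)v)_t=v_{t+1}-Df(x_t)v_t .
\]
This map is onto. Let $s_N(x)$ be the least of its $(N-1)d$ singular values, and put
\[
\tau_N(x)=\min\{s_N(x),\,1/N,\,\delta(x_0),\dots,\delta(x_{N-1})\}.
\]
Passing to a subsegment of the orbit cannot decrease this quantity, since it restricts the adjoint $L_N^*$ to a subspace.

The first lemma uses the determinant argument behind the log-H\"older continuity of the density of states \cite{CS}.

\begin{lemma}\label{lem:singular}
There is $C$ such that for all $n\ge1$ and $m\ge2$, with $N_j=2^jn$,
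\[
\sum_{j=1}^m\frac1{N_j}\int\log(1/\tau_{N_j})\,d\mu\le C\log m .
\]
\end{lemma}
\begin{proof}
By \ref{R1} and invariance, the integral of $\max_{t<N}\log^+(1/\delta(x_t))$ is at most
\[
\int_0^\infty\min(1,N\Lambda e^{-u})\,du=1+\log(N\Lambda).
\]
This term and $\log N$ contribute a bounded amount to the sum. It remains to treat $\lambda_N=\log^+(1/s_N)$. Solving $L_Nv=w$ with $v_0=0$ gives $|v|\le\Lambda^N|w|$, so $\lambda_N\le N\log\Lambda$.

Put $L=L_{N_m}(x)$. Deleting its first $d$ columns leaves a unitriangular matrix. By the Cauchy--Binet formula, the product of its singular values is therefore at least $1$. Each of them is at most $1+\Lambda$. Hence the sum of $\log^+(1/s)$ over all singular values $s$ is at most $N_md\log(1+\Lambda)$. Let $N_m\kappa(u)$ be the $\mu$-expected number of singular values of $L$ below $e^{-u}$. Then
\begin{equation}\label{eq:kappa}
\int_0^\infty\kappa(u)\,du\le d\log(1+\Lambda).
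\end{equation}

Divide the orbit segment of length $N_m$ into pieces of length $N_j$. Each piece with $\lambda_{N_j}>u$ gives a unit vector $w$, supported on the transitions inside that piece, with $|L^*w|<e^{-u}$. Vectors from different pieces have disjoint supports, and so do their images under $L^*$. By the min-max principle, $L$ has at least as many singular values below $e^{-u}$ as there are such pieces. Taking expectations gives $\mu(\lambda_{N_j}>u)\le N_j\kappa(u)$. Therefore
\[
\frac1{N_j}\int\lambda_{N_j}\,d\mu\le\frac1m+\int_{N_j/m}^{N_j\log\Lambda}\kappa(u)\,du .
\]
Each $u$ lies in $O(\log m)$ of these intervals of integration, so \eqref{eq:kappa} finishes the proof.
\end{proof}

\begin{lemma}\label{lem:domination}
There is $C$ such that for all $n,n'\ge1$, $N=n+n'$ and $0<\tau\le1/N$, the measure
\[
(u,v)\mapsto\Leb\big([uv]\cap\{\tau_N\ge\tau\}\big)
\]
on pairs of words of lengths $n,n'$ is bounded above by a sum of at most $\tau^{-C}$ product measures, of total mass at most $4\cdot10^d$.
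\end{lemma}
\begin{proof}
Define $r$ by $\Lambda r^\beta=\tau^2/(10d)$, so that $\Lambda r\le\tau$. For $\mathbf y=(y_0,\dots,y_{N-1})$ put $F(\mathbf y)=(y_{t+1}-f(y_t))_{t<N-1}$. The map $\Phi(\mathbf y)=(y_0,F(\mathbf y))$ is injective and has Jacobian $1$. We first compare true orbits with pseudo-orbits near one orbit, and then sum the comparison.

\smallskip\noindent\emph{Local comparison.} Let $\tau_N(x)\ge\tau$, let $\mathbf x\in\R^{Nd}$ be the orbit segment of $x$, and put $L=L_N(x)$. By \ref{R2}, the map $F$ is defined on $B(\mathbf x,r)$, and $\|DF-L\|\le\Lambda r^\beta$ there. Let $P$ be the orthogonal projection onto the $d$-dimensional space $\ker L$. Let $L^+$ be the right inverse of $L$ with range $(\ker L)^\perp$, so that $\|L^+\|\le1/\tau$. Define
\[
\Psi(\mathbf y)=P(\mathbf y-\mathbf x)+L^+F(\mathbf y),\qquad \mathbf y\in B(\mathbf x,r).
\]
Then $\Psi(\mathbf x)=0$, and $D\Psi-\Id=L^+(DF-L)$ has norm at most $1/(10Nd)$. Consequently $\Psi$ is injective, $\frac12\le\det D\Psi\le2$, and $\Psi(B(\mathbf x,r/2))\supset B(0,0.45r)$.

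For $w\in\ker L$, the point $\mathbf y=\Psi^{-1}(w+L^+\xi)$, where defined, satisfies $F(\mathbf y)=\xi$ and $P(\mathbf y-\mathbf x)=w$. The map $(w,\xi)\mapsto\Phi(\mathbf y)=(y_0,\xi)$ is injective. Its absolute Jacobian lies in $[\gamma/2,2\gamma]$, where $\gamma$ is that of the linear map $(w,\xi)\mapsto w+L^+\xi$. Since it preserves $\xi$, the map $w\mapsto y_0$ has the same two properties for each fixed $\xi$.

If $\xi=0$, only values $|w|<r$ occur. If $|\xi|\le\tau r/5$, every $w$ with $|w|\le r/5$ gives a point $\mathbf y\in B(\mathbf x,r/2)$. Thus, for all $|\xi|\le\tau r/5$,
\begin{equation}\label{eq:local}
\Leb\{y_0:\mathbf y\in B(\mathbf x,r),\ F(\mathbf y)=0\}\le4\cdot5^d\,\Leb\{y_0:\mathbf y\in B(\mathbf x,r/2),\ F(\mathbf y)=\xi\}.
\end{equation}

\smallskip\noindent\emph{Summation.} Fix $u,v$, and choose a maximal $r$-separated family among the orbit segments of points in $[uv]\cap\{\tau_N\ge\tau\}$. As $\mathbf x$ runs over this family, the sets on the left of \eqref{eq:local} cover $[uv]\cap\{\tau_N\ge\tau\}$. The sets on the right are disjoint, because the balls $B(\mathbf x,r/2)$ are disjoint and $\Phi$ is injective. Every $\mathbf y$ in these balls visits the atoms listed in $uv$.

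Put $\eta=\tau r/(5d)$. Let $\xi_{n-1}=z\in[0,\eta)^d$, and let the other components of $\xi$ vanish. We obtain
\[
\Leb([uv]\cap\{\tau_N\ge\tau\})\le4\cdot5^d\,\Leb\{y\in[u]:f^ny+z\in[v]\}.
\]
Now average over $z$. Let $Q$ run over the cubes of the grid $\eta\Z^d$ that meet $X$, and put $Q^*=Q+[0,\eta)^d$. The average of the right side is at most
\[
4\cdot5^d\eta^{-d}\sum_Q\Leb([u]\cap f^{-n}Q)\,\Leb([v]\cap Q^*).
\]
This is a sum of at most $(2/\eta)^d\le\tau^{-C}$ product measures. Since $\Leb(Q^*)=(2\eta)^d$ and $\Leb(X)\le1$, its total mass is at most $4\cdot10^d$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:shadow}]
Put $D_N(x)=\lceil\log(1/\tau_{2N}(f^{-N}x))\rceil$. Then (2) follows from Lemma \ref{lem:singular}.

Let $h=d\mu/d\Leb$, and choose $K$ with $\mu(h>K)<\varepsilon/4$. Let $\cE$ be the set of $x$ such that, for some $n\ge1$, more than $n/4$ of the points $f^{-1}x,\dots,f^{-n}x$ lie in $\{h>K\}$. The maximal ergodic theorem gives $\mu(\cE)<\varepsilon$.

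Let $x$ belong to the set in (1). Since one of its first $N$ iterates is outside $\cE$, at least half of the points $y=f^{-s}x$, $1\le s\le N$, satisfy $h(y)\le K$. All of these points satisfy $\tau_{s+N}(y)\ge e^{-t}$. Also $2N\le e^t$, so we may assume this inequality. By invariance of $\mu$, the measure in (1) is at most
\[
\frac{2K}N\sum_{s=1}^N\ \sum_{u'\text{ of length }s}\Leb\big([u'uv]\cap\{\tau_{s+N}\ge e^{-t}\}\big).
\]
For each $s$, apply Lemma \ref{lem:domination} to the pairs $(u'u,v)$ and sum the first factor of each product measure over $u'$. Altogether we get at most $Ne^{Ct}\le e^{(C+1)t}$ product measures, of total mass at most $8\cdot10^dK$.
\end{proof}

\section{An obstruction to smooth realization}\label{sec:obstruction}

\subsection{The test matrices}

Let $m\ge2$, $k=2^m$ and $\rho=m^{-1/2}$. For $0\le j\le m$ define
\[
J=\begin{pmatrix}1&\ii\rho\\ \ii\rho&1\end{pmatrix},\qquad A_j=J^{\otimes j}-\Id,\qquad P_m(\theta)=\prod_{j=0}^{m-1}\big(1+\ii\rho\cos(2\pi2^j\theta)\big)-1 .
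\]
The coordinates of $\CC^{2^j}$ are indexed by $0\le a<2^j$, and the tensor factors correspond to the binary digits of $a$. Products of this form were used by R.~Salem and A.~Zygmund \cite{SZ} in the central limit theorem for lacunary series.

The matrix $J^{\otimes j}$ is a unitary matrix multiplied by $(1+\rho^2)^{j/2}\le\sqrt e$. The matrix $A_j$ has zero diagonal, and
\begin{equation}\label{eq:norm}
\|A_j\|\le\min\{3,\ (1+\rho)^j-1\}.
\end{equation}
The vector $v_\theta=(e(a\theta))_{a<k}$ is the tensor product of the vectors $(1,e(2^j\theta))$. Hence
\begin{equation}\label{eq:symbol}
\ip{A_mv_\theta}{v_\theta}=kP_m(\theta).
\end{equation}

\begin{lemma}\label{lem:B}
Let $\omega$ be Lebesgue measure on $\TT$ or the uniform probability measure on $k^{-1}\Z/\Z$. There is $\zeta\in\{\pm1,\pm\ii\}$ such that the symmetric set $\{\re(\zeta P_m)\ge1/3\}$ has $\omega$-measure at least $1/144$.
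\end{lemma}
\begin{proof}
The frequencies of $P_m$ are nonzero integers of absolute value less than $k$, so $\int P_m\,d\omega=0$. Also
\[
\int|1+P_m|^2\,d\omega\ge1+\rho^2\sum_{j<m}\int\cos^2(2\pi2^j\theta)\,d\omega\ge\frac32 .
\]
Thus $\int|P_m|^2\,d\omega\ge1/2$. Since $|P_m|\le3$, we have $|P_m|\ge1/2$ on a set of measure at least $1/36$. At each point of this set one of the four values of $\zeta$ works.
\end{proof}

\subsection{An inequality for smooth systems}

\begin{theorem}\label{thm:obstruction}
Let $(M,f,\mu)$ be a smooth system, $\cQ$ a regular partition and $\varepsilon>0$. There is a set $\cE$ with $\mu(\cE)<\varepsilon$ such that the following holds for all sufficiently large integers $\ell$, with $m=\ell^{10}$ and $k=2^m$.

Let $\nu\le\ell\mu$ be a probability measure. Let $\psi:M\to\CC$ satisfy $|\psi|\le1$ and depend only on the $\cQ$-name of length $\ell$. Put
\[
Y=(\psi\circ f^{a\ell})_{0\le a<k},\qquad Y^\cE=\big((\psi1_\cE)\circ f^{a\ell}\big)_{0\le a<k}.
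\]
Then there is a finite partition $\cZ$ with $H_\nu(\cZ)\le k/\ell$ such that
\begin{equation}\label{eq:main}
\big|\E_\nu\ip{A_mY}{Y}\big|\le30\,\E_\nu|\E_\nu(Y|\cZ)|^2+6\,\E_\nu|Y^\cE|^2+k/\ell .
\end{equation}
\end{theorem}

\begin{proof}
Take $\cE$ and $D_N$ from Proposition \ref{prop:shadow}. Expectations and entropies refer to $\nu$. Constants $C$ depend only on the system, $\cQ$ and $\varepsilon$.

A \emph{block of level $j$} is a dyadic interval $I\subset[0,k)$ of $2^j$ integers. We write $I',I''$ for its halves and $Y_I=(Y_a)_{a\in I}$. The vector $Y_I$ takes finitely many values. We choose partitions $\cZ_I$ by induction on the level, using the functional of entropy-constrained quantization \cite{CLG}. Among the partitions that are determined by $Y_I$ and refine $\cZ_{I'}\vee\cZ_{I''}$, let $\cZ_I$ minimize
\begin{equation}\label{eq:cost}
\E|Y_I-\E(Y_I|\cZ_I)|^2+\ell H(\cZ_I).
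\end{equation}
At level $0$ there is no refinement condition. Put $Z_I=\E(Y_I|\cZ_I)$ and $R_I=Y_I-Z_I$. For $I=[0,k)$ we write $\cZ,Z,R$.

The minimum in \eqref{eq:cost} is at most $1$ at level $0$. It is subadditive over the two halves, since their join is a competitor. Hence $H(\cZ)\le k/\ell$.

Put $\Delta_I=Z_I-(Z_{I'},Z_{I''})$. For fixed $a$, the $a$-th coordinates of the $Z_I$ with $I\ni a$ form a martingale indexed by the level. By orthogonality and Doob's inequality,
\begin{equation}\label{eq:mart}
\sum_I\E|\Delta_I|^2\le\E|Z|^2\le k,\qquad\sum_a\E\max_{I\ni a}|(Z_I)_a|^2\le4\,\E|Z|^2 .
\end{equation}

Let $w$ be any function of $Y_I$, and let $W$ be a random vector determined by $\cZ_I$ and $w$. Comparing $\cZ_I$ with its refinement by $w$ in \eqref{eq:cost} gives
\begin{equation}\label{eq:min}
\E\big(2\re\ip{R_I}{W}-|W|^2\big)\le\ell H(w).
\end{equation}
Suppose now that $W$ is $\cZ_I$-measurable. Let $w$ be the indicator of $\{\re\ip{R_I}{W}>0\}$, apply \eqref{eq:min} to $\lambda wW$, and optimize over $\lambda>0$. This gives $\E(\re\ip{R_I}{W})^+\le(\ell\,\E|W|^2)^{1/2}$. Using $\pm W$ and $\pm\ii W$, we conclude that
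\begin{equation}\label{eq:mixed}
\E|\ip{R_I}{W}|\le4(\ell\,\E|W|^2)^{1/2}\qquad\text{for $\cZ_I$-measurable }W.
\end{equation}

Call $I$ \emph{good} at $x$ if $f^{a\ell}x\notin\cE$ for some $a\in I$. Smoothness enters only through the next claim.

\begin{claim}\label{claim:cross}
Let $I$ have level $j\ge1$, put $n=2^{j-1}$, and let $V$ be a unitary $n\times n$ matrix. Then
\[
\E\big(|\ip{VR_{I'}}{R_{I''}}|\,1_{\{I\text{ good}\}}\big)\le C\ell^2\Big(\int D_{2^j\ell}\,d\mu+n^{4/5}\Big).
\]
\end{claim}
\begin{proof}
Let $u,v$ be the two halves of the name of length $2^j\ell$ starting at time $\ell\min I$, and put $D=D_{2^j\ell}\circ f^{\ell\min I}$. Then $\E D\le\ell\int D_{2^j\ell}\,d\mu$. The vector $F=VR_{I'}$ is a function of $u$, and $G=R_{I''}$ is a function of $v$. We set them equal to zero on words of $\nu$-probability zero. Always $|F|^2,|G|^2\le4n$. Put $r=\lceil\sqrt n\rceil$.

Let $t$ run over the $j$ values $1,2,4,\dots,n$. Consider one of the product measures given for $t$ by Proposition \ref{prop:shadow}(1), and normalize it to a probability measure. Let $\Pi$ be the orthogonal projection onto the span of $r$ leading eigenvectors of the second moment matrix of $G$ under this measure. The other eigenvalues are at most $4n/r$. Since $F$ and $G$ are independent under this measure, the mean of $|\ip{F}{G-\Pi G}|^2$ is at most $16n^2/r$.

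Let $\cP_t$ consist of these projections and the zero projection, and put
\[
e_t=\min_{\Pi\in\cP_t}|\ip{F}{G-\Pi G}|.
\]
The total mass of the product measures is at most $C$, and $\nu\le\ell\mu$. Hence
\begin{equation}\label{eq:et}
\E\big(e_t^2\,1_{\{I\text{ good},\ D\le t\}}\big)\le C\ell n^{3/2}.
\end{equation}

Next we show that these projections capture little of $F$ and $G$. In the range of each $\Pi\in\cP_t$ choose a $1$-net of the ball of radius $2\sqrt n$, with at most $(1+4\sqrt n)^{2r}$ points. Let $\cV_t$ be the union of these nets, and put $c_t=\log(j\,\#\cV_t)$. Then $c_t\le C(t+n^{4/5})$. Define
\[
\xi=\max_t\max_{W\in\cV_t}\big(2\re\ip{F}{W}-|W|^2-\ell c_t\big).
\]
A maximizing pair $w=(t,W)$ can be chosen as a function of $Y_{I'}$. The weights $e^{-c_t}$ sum to $1$ over all pairs, so $H(w)$ is at most the expectation of $c_t$ at this pair. Thus \eqref{eq:min}, applied to $V^{-1}W$, gives $\E\xi\le0$.

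For $W$ in the range of $\Pi$ we have $2\re\ip{F}{W}-|W|^2=|\Pi F|^2-|\Pi F-W|^2$. Therefore, for all $t$ simultaneously,
\[
\max_{\Pi\in\cP_t}|\Pi F|^2\le1+\xi+\ell c_t .
\]
The same holds for $G$, with a variable $\xi'$ satisfying $\E\xi'\le0$.

Now let $t=t(x)$ be the least power of $2$ that is at least $\min(D,n)$. Then $t\le2D$. If $D>n$, then $|\ip FG|\le4D$. Otherwise we split $\ip FG=\ip{\Pi F}{\Pi G}+\ip{F}{G-\Pi G}$, with $\Pi$ attaining $e_t$. In all cases,
\[
|\ip FG|\,1_{\{I\text{ good}\}}\le\Big(1+\frac{\xi+\xi'}2+\ell c_t\Big)+4D+e_t\,1_{\{I\text{ good},\ D\le t\}},
\]
since the expression in parentheses is nonnegative. Summing \eqref{eq:et} over the $j$ values of $t$ shows that the last term has expectation at most $(Cj\ell n^{3/2})^{1/2}\le C\ell n^{4/5}$. The other terms have expectation at most $C\ell(\E D+n^{4/5})$. This proves the claim.
\end{proof}

For a block $I$ of level $j$ put $b_I=\ip{A_jR_I}{R_I}$. We have $(R_{I'},R_{I''})=R_I+\Delta_I$ and
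\[
A_j=\begin{pmatrix}A_{j-1}&\ii\rho J^{\otimes(j-1)}\\ \ii\rho J^{\otimes(j-1)}&A_{j-1}\end{pmatrix}.
\]
Expanding the quadratic form of $A_j$ at this vector in both ways gives
\begin{equation}\label{eq:rec}
\begin{aligned}
b_I-b_{I'}-b_{I''}={}&\ii\rho\big(\ip{J^{\otimes(j-1)}R_{I'}}{R_{I''}}+\ip{J^{\otimes(j-1)}R_{I''}}{R_{I'}}\big)\\
&-\big(\ip{A_jR_I}{\Delta_I}+\ip{A_j\Delta_I}{R_I}\big)-\ip{A_j\Delta_I}{\Delta_I}.
\end{aligned}
\end{equation}
At each point $x$, sum \eqref{eq:rec} over the good blocks of level greater than $\ell$. A block containing a good block is good, so the left side telescopes. It equals $\ip{A_mR}{R}$ minus the sum of $b_I$ over a family of disjoint blocks, each of which has level $\ell$ or is not good. We bound the expected absolute value of each contribution.
\begin{itemize}
\item By Claim \ref{claim:cross} and Proposition \ref{prop:shadow}(2), the first terms on the right contribute at most
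\[
C\rho\ell^2\sum_{j=1}^m\frac k{2^j}\Big(\int D_{2^j\ell}\,d\mu+2^{4j/5}\Big)\le Ck\rho\ell^3\log m\le Ck\ell^{-2}\log\ell .
\]
\item There are fewer than $2^{-\ell}k$ blocks of level greater than $\ell$. By \eqref{eq:mixed}, \eqref{eq:mart} and the Cauchy--Schwarz inequality, the second terms contribute at most $24k(\ell2^{-\ell})^{1/2}$.
\item By \eqref{eq:norm} and \eqref{eq:mart}, the third terms contribute at most $3\E|Z|^2$.
\item By \eqref{eq:norm}, the remaining blocks of level $\ell$ contribute at most $4k\|A_\ell\|\le8k\ell^{-4}$.
\item If $I$ is not good, then $Y_I=Y_I^\cE$, so $|b_I|\le6|Y_I^\cE|^2+6|Z_I|^2$. By \eqref{eq:mart}, the remaining blocks of this kind contribute at most $6\E|Y^\cE|^2+24\E|Z|^2$.
\end{itemize}
For large $\ell$ we obtain $\E|\ip{A_mR}{R}|\le27\E|Z|^2+6\E|Y^\cE|^2+k/\ell$. Finally, $\E(R|\cZ)=0$ gives $\E\ip{A_mY}{Y}=\E\ip{A_mR}{R}+\E\ip{A_mZ}{Z}$, and \eqref{eq:main} follows.
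\end{proof}

\section{Good cyclic approximations without smooth models}\label{sec:cyclic}

\subsection{A probabilistic lemma}

We first find sequences of signs that are subgaussian and correlate with the test matrix.

\begin{lemma}\label{lem:signs}
There is an absolute constant $\gamma_0>0$ with the following property. For every $m\ge2$ there is an ergodic stationary process $(X_a)_{a\in\Z}$ with values $\pm1$ such that $X=(X_a)_{0\le a<k}$, $k=2^m$, satisfies
\[
\E\exp(\re\ip Xv)\le\exp(|v|^2)\quad\text{for all }v\in\CC^k,\qquad|\E\ip{A_mX}{X}|\ge2\gamma_0k .
\]
\end{lemma}
\begin{proof}
Let $B$ be the set given by Lemma \ref{lem:B} for Lebesgue measure. Let $(G_a)$ be the real centered Gaussian process with spectral density $1_B/\Leb(B)$, and put $G=(G_a)_{a<k}$. The covariance matrix of $G$ has norm at most $144$. By \eqref{eq:symbol}, $|\E\ip{A_mG}{G}|\ge k/3$.

Put $\gamma=1/36$, and let $\bar X_a$ be the point of $[-1,1]$ nearest to $\gamma G_a$. Given the Gaussian process, let the $X_a$ be independent signs with means $\bar X_a$. The process $(X_a)$ is a factor of the product of a mixing process and an independent process, so it is ergodic.

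For the first inequality we may take $v$ real. Hoeffding's lemma bounds the conditional expectation of $\exp\ip{X-\bar X}{v}$ by $\exp(|v|^2/2)$. The variable $\ip{\bar X}{v}$ has mean zero and is a function of a standard Gaussian vector with Lipschitz constant $12\gamma|v|\le|v|$. Gaussian concentration \cite[Theorem 5.5]{BLM} then gives $\E\exp\ip{\bar X}{v}\le\exp(|v|^2/2)$.

Since $A_m$ has zero diagonal, $\E\ip{A_mX}{X}=\E\ip{A_m\bar X}{\bar X}$. From $|\bar X_a-\gamma G_a|\le(\gamma G_a)^2/4$ we get $\E|\bar X-\gamma G|^2\le\gamma^4k$. Also $\E|\bar X|^2\le\gamma^2k$. Hence
\[
|\E\ip{A_mX}{X}|\ge\gamma^2k/3-6\gamma^3k=\gamma^2k/6.\qedhere
\]
\end{proof}

\subsection{Construction process and some basic ergodic properties}

We choose powers of three $\ell_i,q_i$ and words $w_i\in\{\pm1\}^{q_i}$ inductively, starting with $\ell_1=3$. Suppose that $\ell_i$ is given, and put $m_i=\ell_i^{10}$ and $k_i=2^{m_i}$.
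\begin{enumerate}[label=(\roman*)]
\item\label{step1} Fix a typical realization $(X^i_b)_{b\ge0}$ of the process in Lemma \ref{lem:signs} for $m_i$. Choose $q_i$ so large that $L_i=\lfloor q_i/(i+1)\rfloor\ge2k_i$ and the following holds. If $b$ is uniform in $[0,L_i-k_i)$, then the law of the window $(X^i_{b+a})_{a<k_i}$ is at most twice the law of $X$, and the mean of the quadratic form of $A_{m_i}$ on this window has absolute value at least $\gamma_0k_i$. This is possible by the ergodic theorem.
\item Put $w_i(b)=(-1)^bX_b^i$ for $0\le b<L_i$, and $w_i(b)=1$ for $L_i\le b<q_i$.
\item\label{step3} Put $Q_i=\ell_i^2q_i$. Choose $\ell_{i+1}\ge Q_i^2$ so large that $\log a_n\ge Q_i$ for all $n\ge\sqrt{\ell_{i+1}}$.
\end{enumerate}
Let $\alpha_i=\sum_{j\le i}1/Q_j$ and $\alpha=\lim\alpha_i$. The reduced denominator of $\alpha_i$ is $Q_i$, and $0<\alpha-\alpha_i<2/Q_{i+1}$. In particular $\alpha$ is irrational. With $\{\cdot\}$ denoting the fractional part, define
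\[
b_i(x)=\lfloor q_i\{\ell_ix\}\rfloor,\qquad u_i(x)=w_i(b_i(x)),\qquad W_i=u_1\cdots u_i .
\]
The functions $b_i$ are independent, since they depend on disjoint sets of ternary digits of $x$.

The function $u_i$ is invariant under translation by $\alpha_{i-1}$ and has at most $\ell_iq_i$ discontinuities. Hence $u_i(x+\alpha)\ne u_i(x)$ on a set of measure at most $2\ell_iq_i/Q_i=2/\ell_i$, and
\begin{equation}\label{eq:tail}
\Leb\{x:u_j(x+\alpha)\neq u_j(x)\text{ for some }j>i\}\le3/\ell_{i+1}.
\end{equation}
So the product $c(x)=-\prod_ju_j(x)u_j(x+\alpha)$ is defined almost everywhere. Let $T(x,s)=(x+\alpha,c(x)s)$, acting with the product of Lebesgue measure and the uniform measure. For $g(x,s)=s$ we have
\begin{equation}\label{eq:g}
g(T^t(x,s))=(-1)^ts\prod_ju_j(x)u_j(x+t\alpha).
\end{equation}

\begin{lemma}\label{lem:basic}
The transformation $T$ admits a good cyclic approximation and has complexity below $(a_n)$.
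\end{lemma}
\begin{proof}
Let $\xi_i$ be the partition into the $2Q_i$ sets $[\frac a{Q_i},\frac{a+1}{Q_i})\times\{s\}$. Since $Q_i$ is odd, the rotation $(x,s)\mapsto(x+\alpha_i,-s)$ permutes $\xi_i$ cyclically. As in the AbC method, we conjugate it by $(x,s)\mapsto(x,W_i(x)s)$, which preserves $\xi_i$. This gives the cyclic permutation
\[
T_i(x,s)=\big(x+\alpha_i,\,-sW_i(x)W_i(x+\alpha_i)\big).
\]
The points $T(x,s)$ and $T_i(x,s)$ lie in the same atom unless $x$ is within $\alpha-\alpha_i$ of a multiple of $1/Q_i$ or belongs to the set in \eqref{eq:tail}. These exceptions have measure $O(1/\ell_{i+1})=o(1/Q_i)$. This proves the first assertion.

The function $e(x)$ is slow because it is an eigenfunction. By Lemma \ref{lem:slow}, it remains to show that $g$ is slow. Let $\sqrt{\ell_i}\le n<\sqrt{\ell_{i+1}}$ and $0\le t<n$. We have $u_i=1$ outside a set of measure $1/(i+1)$. By \eqref{eq:tail} and \eqref{eq:g},
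\[
g(T^t(x,s))=(-1)^ts\,W_{i-1}(x)W_{i-1}(x+t\alpha)
\]
outside a set of measure $2/(i+1)+3n/\ell_{i+1}$, which tends to zero. For a fixed large integer $r$, divide each of the two circles into $rQ_{i-1}$ equal intervals. The right side is constant on all but a proportion $1/r$ of them. By \ref{step3}, the number of intervals is at most $2r\log a_n$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}

Consider the sets
\[
E_i=\{b_i<L_i-k_i\}\ \subset\ E_i'=\{b_i<L_i\}.
\]
The measure of $E_i'$ is at least $1/(2i+2)$, and that of $E_i$ is at least half as large.

Write $\ell=\ell_i$, $m=m_i$ and $k=k_i$. Modulo $1$ we have $a\ell\alpha=a/(\ell q_i)+a\ell(\alpha-\alpha_i)$. Exclude the points $x$ that are within $k\ell(\alpha-\alpha_i)$ of a multiple of $1/(\ell q_i)$, and those for which some $u_j$ with $j>i$ changes during the first $k\ell$ steps. Since $k\ell\le Q_i$, the excluded set has measure $O(1/Q_i)=o(1/i)$.

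Take any other point of $E_i$ and any $a<k$. Translation by $a\ell\alpha$ increases $b=b_i(x)$ by $a$. It also keeps $x$ in the same interval $[\frac r\ell,\frac{r+1}\ell)$, on which $W_{i-1}$ is constant. Thus \eqref{eq:g} gives
\begin{equation}\label{eq:window}
T^{a\ell}(x,s)\in E_i',\qquad g(T^{a\ell}(x,s))=\Gamma_a,\qquad\text{where }\Gamma_a=sX_b^iX_{b+a}^i .
\end{equation}

Suppose that $T$ is a factor of a smooth system $(M,f,\mu)$, and lift all these sets and functions to $M$. Let $\varepsilon>0$. Choose a regular partition and a function $\psi$, constant on its atoms, with $|\psi|\le1$ and $\|\psi-g\|_2<\varepsilon$. Take $\cE$ from Theorem \ref{thm:obstruction} with $\mu(\cE)<\varepsilon^2$. The bounded function $h=|\psi-g|^2+1_\cE$ has integral less than $2\varepsilon^2$.

The sets $E_i'$ are independent and the sum of their measures diverges. Hence
\[
\sum_{i\le n}1_{E_i'}\Big/\sum_{i\le n}\mu(E_i')\longrightarrow1\quad\text{in }L^2 .
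\]
Integrating against $h$ shows that $\int_{E_i'}h\,d\mu\le2\varepsilon^2\mu(E_i')$ for infinitely many $i$. We let $i\to\infty$ along these values.

Put $\nu=\mu(\,\cdot\,|E_i)$. Then $\nu\le(4i+4)\mu\le\ell\mu$ for large $i$. Let $Y$, $Y^\cE$ and $\cZ$ be as in Theorem \ref{thm:obstruction}. By \eqref{eq:window} and invariance of $\mu$,
\[
\E_\nu|Y-\Gamma|^2+\E_\nu|Y^\cE|^2\le(4\varepsilon^2+o(1))k .
\]
Under $\nu$, the vector $\Gamma$ is the random window of step \ref{step1} multiplied by an independent uniform sign. Hence $|\E_\nu\ip{A_m\Gamma}{\Gamma}|\ge\gamma_0k$. Moreover, Lemma \ref{lem:entropy} applies with $K=s^2=2$ and gives
\[
\E_\nu|\E_\nu(\Gamma|\cZ)|^2\le4(k/\ell+\log2)=o(k).
\]
Thus the left side of \eqref{eq:main} is at least $(\gamma_0-O(\varepsilon)-o(1))k$, while the right side is at most $(O(\varepsilon^2)+o(1))k$. The implied constants are absolute, so for small $\varepsilon$ this is a contradiction. Together with Lemma \ref{lem:basic}, this proves Theorem \ref{thm:A}. \qed

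\section{A spectrum that no ergodic smooth system shares}\label{sec:spectral}

\paragraph{Outline of the proof:} We build a measure on a Kronecker set. At stage $i$ a fraction $1/(i+1)$ of the mass is moved onto small copies of the set in Lemma \ref{lem:B}. Almost every point is moved infinitely often. So if a smooth system shares part of the spectrum, we can isolate one of these copies by a linear filter, and the left side of \eqref{eq:main} is large. The Kronecker property and ergodicity make the right side small.

\subsection{Construction process and some basic ergodic properties}

We construct finite families $\cI_i$ of disjoint closed intervals with positive masses, starting with the single interval $[\frac18,\frac14]$ of mass $1$. Put $\epsilon_i=1/(i+1)$. Given $\cI_i$, let $w_i$ be its least mass, and put $v_i=\epsilon_i(w_i/4)^i$. Let $\mathbb G_i$ be the torus of vectors $z=(z_I)_{I\in\cI_i}$ with $|z_I|=1$.

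Choose rational points $\alpha_I$ and a rational $0<\delta_i<\delta_{i-1}/2$, where $\delta_0=1$, such that $\hat I=[\alpha_I-2\delta_i,\alpha_I+2\delta_i]\subset I$ for all $I\in\cI_i$ and:
\begin{enumerate}[label=(K\arabic*)]
\item\label{K1} for every $z\in\mathbb G_i$ there is $n\in\Z$ with $|e(n\theta)-z_I|\le1/i$ for all $I\in\cI_i$ and $\theta\in\hat I$;
\item\label{K2} the points $\alpha_c=\sum_Ic_I\alpha_I\in\TT$, for integer vectors $c$ with $\sum|c_I|\le i$, are more than $10i\delta_i$ apart;
\item\label{K3} $(\#\cI_i)^2\le\log\log a_n$ for all $n\ge1/\delta_i$.
\end{enumerate}
To do so, first take interior points of the intervals that are rationally independent together with $1$. Their integer combinations are distinct in $\TT$. By Kronecker's theorem and compactness, finitely many $n$ suffice to approximate every $z$ within $1/(2i)$ at these points. It is then enough to take the $\alpha_I$ close to them and $\delta_i$ small.

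Next choose a perfect square $\ell_i$ such that all $\ell_i\alpha_I$ and $\ell_i\delta_i$ are integers and
\begin{equation}\label{eq:ell}
\ell_i\delta_i^2v_i\ge i .
\end{equation}
Put $m_i=\ell_i^{10}$ and $k_i=2^{m_i}$. Lemma \ref{lem:B} gives a set $B_i\subset\{0,\dots,k_i-1\}$ and a fourth root of unity $\zeta_i$ with
\begin{equation}\label{eq:Bi}
\#B_i\ge k_i/144,\qquad\re\big(\zeta_iP_{m_i}(b/k_i)\big)\ge1/3\quad\text{for }b\in B_i .
\end{equation}
Put $o_{i,b}=\delta_i+b/(k_i\ell_i)$ and $\eta_i=1/(4ik_i\ell_i)$. The \emph{children} of $I$ are the closed intervals of radius $\eta_i$ centered at $\alpha_I+o$, where the \emph{offset} $o$ is $0$ or $\pm o_{i,b}$ with $b\in B_i$. They are disjoint and lie in $\hat I$. The child with offset $0$ receives the fraction $1-\epsilon_i$ of the mass of $I$. The other children share the rest equally. The children of all intervals of $\cI_i$ form $\cI_{i+1}$.

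The masses define a probability measure $\tau$ on $K=\bigcap_i\bigcup_{I\in\cI_i}I$. A $\tau$-random point has independent, symmetrically distributed offsets at the different stages. The measure $\tau$ is nonatomic, since $\prod(1-\epsilon_i)=0$. Let $\sigma$ be the law of a $\tau$-random point multiplied by an independent uniform sign. Let $T$ be the Gaussian automorphism of $\sigma$. It is weakly mixing.

\begin{lemma}\label{lem:gaussslow}
The transformation $T$ has complexity below $(a_n)$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:slow}, it suffices to show that the zero coordinate $g$ of the Gaussian process is slow. Let $1/\delta_i\le n<1/\delta_{i+1}$, and fix a large integer $r$.

The part of $K$ in any interval of $\cI_{i+1}$ has diameter at most $4\delta_{i+1}\le4/n$. Keep only the children with offset $0$. We see that $\sigma$ is carried, up to mass $\epsilon_i$, by $R=2r\,\#\cI_i$ disjoint arcs of length at most $4/(rn)$. Let $\theta_j$ be a point of the $j$-th arc, and let $g_j$ be the spectral projection of $g$ to this arc. For $0\le t<n$,
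\[
\Big\|g\circ T^t-\sum_je(t\theta_j)g_j\Big\|_2\le8\pi/r+\sqrt{\epsilon_i}.
\]
Since $\sum\|g_j\|_2^2\le1$, all $|g_j|$ are at most $r$ outside a set of measure $r^{-2}$. Outside this set, round each $g_j$ to precision $1/(rR)$. This changes the sum by at most $1/r$. The resulting partition has at most $1+(Cr^2R)^{2R}$ atoms. By \ref{K3}, this is at most $(\log a_n)^{C_r}$, where $C_r$ depends only on $r$.
\end{proof}

\subsection{Functions with spectrum in sums of a Kronecker set}

Fix $p\ge1$. Let $K_p$ be the compact set of sums $\pm\theta_1\pm\dots\pm\theta_p$ with $\theta_j\in K$. The \emph{count} at stage $i$ of such a signed tuple is the integer vector $c=(c_I)_{I\in\cI_i}$, where $c_I$ is the sum of the signs of those $\theta_j$ that lie in $I$. Then $\sum|c_I|\le p$, and the sum of the tuple is within $2p\delta_i$ of $\alpha_c$.

Let $U$ be the Koopman operator of any measure-preserving transformation. Let $\cH_p$ be the space of functions whose spectral measure is carried by $K_p$. Given $z\in\mathbb G_i$, property \ref{K1} at later stages gives integers $n_r$ with $e(n_r\theta)\to z_I$ uniformly on $K\cap I$, for each $I\in\cI_i$. So $e(n_r\theta)$ converges uniformly on $K_p$ to $z^c=\prod z_I^{c_I}$, where $c$ is the count of any tuple with sum $\theta$. Since this holds for all $z$, the count depends only on $\theta$.

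Thus every $h\in\cH_p$ is a finite sum of spectral projections $h_c$, indexed by the counts, and
\[
U^{n_r}h\longrightarrow V_zh:=\sum_cz^ch_c\quad\text{in }L^2 .
\]
Powers of $U$ preserve joint distributions. Hence for $h^1,\dots,h^n\in\cH_p$,
\begin{equation}\label{eq:law}
(V_zh^1,\dots,V_zh^n)\quad\text{has the same law as}\quad(h^1,\dots,h^n).
\end{equation}

We also use the following inequality of A.~Bonami. If $P(z)=\sum_ca_cz^c$ is a trigonometric polynomial on a torus of any dimension, and all its frequencies satisfy $\sum|c_I|\le p$, then
\begin{equation}\label{eq:bonami}
\int|P|^4\,dz\le9^p\Big(\int|P|^2\,dz\Big)^2 .
\end{equation}
This follows by tensorization from the fact that the Poisson kernel of radius $3^{-1/2}$ is a contraction from $L^2(\TT)$ to $L^4(\TT)$, see \cite{Bo,We}.

The use of ergodicity in the next lemma follows the theorem of C.~Foia\c{s} and \c{S}.~Str\u{a}til\u{a} \cite{FS}, which shows that for $p=1$ the functions in question are Gaussian.

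\begin{lemma}\label{lem:L4}
If the transformation is ergodic, then $\|h\|_4^4\le4\cdot9^p\|h\|_2^4$ for all $h\in\cH_p$.
\end{lemma}
\begin{proof}
Assume $\|h\|_2=1$. Using the decomposition at stage $i$, put
\[
q_i=\sum_c|h_c|^2=\int_{\mathbb G_i}|V_zh|^2\,dz .
\]
We first show that $q_i\to1$ in $L^1$. Let $z(t)=(e(t\alpha_I))_{I\in\cI_i}$. Then $\|U^th-V_{z(t)}h\|_2\le4\pi p|t|\delta_i$. By invariance of Haar measure, $q_i=\int\frac1n\sum_{t<n}|V_zV_{z(t)}h|^2\,dz$ for every $n$. So \eqref{eq:law} gives
\[
\limsup_{i\to\infty}\|q_i-1\|_1\le\limsup_{i\to\infty}\Big\|\frac1n\sum_{t<n}|V_{z(t)}h|^2-1\Big\|_1=\Big\|\frac1n\sum_{t<n}|U^th|^2-1\Big\|_1 .
\]
The right side tends to zero as $n\to\infty$, by ergodicity.

By \eqref{eq:law} applied to the functions $h_c$, the law of $(V_zh,q_i)$ does not depend on $z$. Hence \eqref{eq:bonami} gives
\[
\E\big(|h|^41_{\{q_i\le2\}}\big)=\E\Big(1_{\{q_i\le2\}}\int|V_zh|^4\,dz\Big)\le4\cdot9^p .
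\]
The result follows from Fatou's lemma, along a subsequence on which $q_i\to1$ almost everywhere.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}

Suppose that an ergodic smooth system $(M,f,\mu)$ is not spectrally disjoint from $T$. Then, for some $p\ge1$, the functions on $M$ whose spectral measure is absolutely continuous with respect to $\sigma^{*p}$ form a nonzero subspace. By density, some function $\varphi$ that is constant on the atoms of a regular partition has a nonzero projection onto this subspace. We may assume $|\varphi|\le1$. Thus
\[
\sigma_\varphi=h\,\sigma^{*p}+\sigma',\qquad\sigma'\perp\sigma^{*p},\qquad\int h\,d\sigma^{*p}>0 .
\]
Fix $\varepsilon>0$ with $24\cdot3^p\sqrt\varepsilon<1/6$, and take $\cE$ from Theorem \ref{thm:obstruction}.

\paragraph{Step 1: Choice of a frequency band.} The measure $\sigma^{*p}$ is the law of the sum of a random signed tuple. Consider the event that exactly one of its $p$ signed offsets at stage $i$ is nonzero, and that this offset is positive. It has probability $\frac p2\epsilon_i(1-\epsilon_i)^{p-1}$. These events are independent, so almost surely infinitely many occur.

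By the Lebesgue--Besicovitch differentiation theorem, we can fix a tuple for which this happens and whose sum $\theta_*$ satisfies $h(\theta_*)>0$ and
\begin{equation}\label{eq:density}
\big|\sigma_\varphi-h(\theta_*)\sigma^{*p}\big|\big(B(\theta_*,r)\big)=o\big(\sigma^{*p}(B(\theta_*,r))\big)\quad\text{as }r\to0 .
\end{equation}
From now on $i\to\infty$ along the stages at which the event occurs for this tuple. We drop the index $i$ from $\delta,\ell,m,k,\eta$ and $B$.

Let $c$ be the count of our tuple at stage $i$, and put $\theta_0=\alpha_c+\delta$. Then $\ell\theta_0\in\Z$. For $b\in B$, let $\Omega_b\subset K_p$ be the set of sums of tuples with count $c$ whose only nonzero signed offset at stage $i$ is $o_{i,b}$. It is compact and lies within $p\eta$ of $\theta_0+b/(k\ell)$. For large $i$ the sets $\Omega_b$ are disjoint and lie within $2/\ell$ of $\theta_0$. One of them contains $\theta_*$. Since $\ell\delta\to\infty$, they all lie in the ball $\Omega=B(\theta_*,\delta/2)$.

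Let $\pi_c\ge(w_i/2)^p$ be the probability of the count $c$, and put
\[
v=\pi_c\,\frac p2\,\epsilon_i(1-\epsilon_i)^{p-1}\ge v_i,\qquad V=h(\theta_*)\,v .
\]
By \eqref{eq:ell},
\begin{equation}\label{eq:V}
1/\ell\le1/(\ell\delta^2)=o(V).
\end{equation}
The signed offsets at stage $i$ are independent of the count, so $\sigma^{*p}(\Omega_b)\ge v/\#B$. Conversely, a tuple whose sum lies in $\Omega$ has count $c$, by \ref{K2}. It must have either a single nonzero signed offset, which is positive, or at least two nonzero offsets. Hence
\[
\sigma^{*p}(\Omega)\le v+\pi_cp^2\epsilon_i^2=(1+o(1))v .
\]
Together with \eqref{eq:density}, these two bounds give
\[
\sum_{b\in B}\Big|\sigma_\varphi(\Omega_b)-\frac V{\#B}\Big|+\sigma_\varphi\Big(\Omega\setminus\bigcup_{b\in B}\Omega_b\Big)=o(V).
\]
Let $g_b$ be the spectral projection of $\varphi$ to $\Omega_b$, and let $B'$ be the set of $b\in B$ with $\|g_b\|_2^2\le2V/\#B$. The last estimate implies
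\begin{equation}\label{eq:mass}
\sum_{b\in B'}\|g_b\|_2^2=(1+o(1))V,\qquad\sigma_\varphi\Big(\Omega\setminus\bigcup_{b\in B'}\Omega_b\Big)=o(V).
\end{equation}

\paragraph{Step 2: The left side of \eqref{eq:main}.} Define
\[
\psi=\frac1{\sqrt\ell}\sum_{0\le t<\sqrt\ell}e(-t\theta_0)\,\varphi\circ f^t .
\]
This function is bounded by $1$ and depends only on the name of length $\ell$. Let $Y$, $Y^\cE$ and $\cZ$ be given by Theorem \ref{thm:obstruction} with $\nu=\mu$. We compare $Y$ with the vector $\Gamma$ defined by
\[
\Gamma_a=\sum_{b\in B'}e(ab/k)\,g_b,\qquad0\le a<k .
\]

The function $Y_a$ is obtained from $\varphi$ by the spectral multiplier $e(a\ell\theta)Q(\theta)$, where
\[
Q(\theta)=\frac1{\sqrt\ell}\sum_{0\le t<\sqrt\ell}e(t(\theta-\theta_0)),\qquad|Q|\le1 .
\]
On $\Omega_b$ we have $Q=1+O(\ell^{-1/2})$ and $e(a\ell\theta)=e(ab/k)+O(p/i)$. Outside $\Omega$ the distance to $\theta_0$ is at least $\delta/4$, so $|Q|^2\le4/(\ell\delta^2)$ there. By \eqref{eq:V} and \eqref{eq:mass},
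\begin{equation}\label{eq:close}
\|Y_a-\Gamma_a\|_2^2=o(V)\qquad\text{uniformly in }a<k .
\end{equation}
The $g_b$ are orthogonal, so \eqref{eq:symbol} gives $\E\ip{A_m\Gamma}{\Gamma}=k\sum_{b\in B'}P_m(b/k)\|g_b\|_2^2$. From \eqref{eq:Bi}, \eqref{eq:mass} and \eqref{eq:close} we conclude that
\begin{equation}\label{eq:left}
|\E\ip{A_mY}{Y}|\ge\big(\tfrac13-o(1)\big)kV .
\end{equation}

\paragraph{Step 3: The right side of \eqref{eq:main}.} The law of $(g_b)_{b\in B'}$ is invariant under arbitrary changes of sign of the coordinates. Indeed, given signs $s_b$, let $z\in\mathbb G_{i+1}$ equal $s_b$ on the children with offset $\pm o_{i,b}$, $b\in B'$, and equal $1$ on the other children. Then $V_zg_b=s_bg_b$, and \eqref{eq:law} applies.

Fix $\lambda>0$. Put $s^2=2\lambda V/\#B$ and $g_b'=g_b1_{\{|g_b|\le s\}}$. Lemma \ref{lem:L4} and the definition of $B'$ give
\[
\sum_{b\in B'}\|g_b-g_b'\|_2^2\le s^{-2}\sum_{b\in B'}\|g_b\|_4^4\le8\cdot9^p\,V/\lambda .
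\]
The vector $(g_b')$ also has a sign-invariant law, and its coordinates are bounded by $s$. Averaging over signs and using $\cosh x\le\exp(x^2/2)$ shows that it satisfies the hypothesis of Lemma \ref{lem:entropy} with $K=1$. Therefore
\[
\sum_{b\in B'}\|\E(g_b'|\cZ)\|_2^2\le2s^2k/\ell\le576\,\lambda V/\ell .
\]
Taking $\lambda=\sqrt\ell$, we obtain $\sum_{b\in B'}\|\E(g_b|\cZ)\|_2^2=o(V)$. Parseval's identity on $\Z/k\Z$ and \eqref{eq:close} now give
\[
\E|\E(Y|\cZ)|^2=o(kV).
\]

Finally, $\psi=Y_0$. By \eqref{eq:close}, the Cauchy--Schwarz inequality and Lemma \ref{lem:L4} applied to $\Gamma_0$,
\[
\frac1k\,\E|Y^\cE|^2=\|\psi1_\cE\|_2^2\le2\sqrt\varepsilon\,\|\Gamma_0\|_4^2+o(V)\le\big(4\cdot3^p\sqrt\varepsilon+o(1)\big)V .
\]
By \eqref{eq:V} and the choice of $\varepsilon$, the right side of \eqref{eq:main} is at most $(\frac16+o(1))kV$. This contradicts \eqref{eq:left}.

Thus $T$ is spectrally disjoint from every ergodic smooth system. Since ergodicity is a spectral property, $T$ is not spectrally isomorphic to any smooth system. Together with Lemma \ref{lem:gaussslow}, this proves Theorem \ref{thm:B}. \qed

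\subsection{Proof of Corollary \ref{cor:C}}

By a diagonal argument, there is a sequence $c_n\to\infty$ such that, for all rational $0<t<t'$, we have $c_n\le a_n(t')/a_n(t)$ for large $n$. Let $T$ be given by Theorem \ref{thm:B} for $(c_n)$, and let $T'$ be ergodic. Since $T$ is weakly mixing, $T'\times T$ is ergodic. Its maximal spectral type dominates that of $T$, so it is not spectrally isomorphic to a smooth system.

For finite partitions $\cP',\cP$ of the two factors and large $n$,
\[
S_{\cP'\times\cP}(T'\times T,n,2\varepsilon)\le S_{\cP'}(T',n,\varepsilon)\,S_\cP(T,n,\varepsilon)\le\frac{a_n(t')}{a_n(t)}\,S_{\cP'}(T',n,\varepsilon).
\]
Product partitions generate, and $t'-t$ can be arbitrarily small. Hence the upper and lower slow entropies of $T'\times T$ are at most those of $T'$. The opposite inequalities hold because $T'$ is a factor. \qed

\end{document}
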